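\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Cont}{\mathrm{Cont}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Positive loops on the cosphere bundles of exotic spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 53D10; Secondary: 53D35, 57R60}

\begin{abstract}
We prove that the cosphere bundle of every homotopy sphere of dimension other than four carries a positive loop of contactomorphisms. The same holds for the connected sum of such a sphere with a compact rank one symmetric space. This gives the converse of the contact Bott--Samelson theorem for simply connected manifolds of odd dimension. Along the way we show that reparametrizing a Lagrangian sphere by an exotic diffeomorphism changes its Dehn twist only by a symplectic mapping class of finite order.
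\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Let $(Y,\xi)$ be a closed co-oriented contact manifold. A loop of contactomorphisms is \emph{positive} if it moves every point positively transversely to $\xi$ at all times. Eliashberg and Polterovich \cite{EP} showed that non-negative isotopies define a partial order on $\Cont_0(Y,\xi)$ exactly when there is no such loop. Positive loops of Legendrian submanifolds play the same role for a Legendrian isotopy class \cite{CN2}.

Legendrian loops are plentiful. Liu \cite{Li} found them for all loose Legendrians, and Pancholi, P\'erez and Presas \cite{PPP} produce them by rotating the disk factor of a neighborhood $N\times D^2$. As the latter authors point out, a loop of contactomorphisms is much harder to obtain, because an ambient extension of a Legendrian loop has no reason to close up. Such loops are known to come from non-negative circle actions \cite{EP}, and to exist on certain subcritically fillable or overtwisted manifolds and their relatives \cite{EKP,CP,HS,He}.

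For cosphere bundles $ST^*M$, the existence problem is a contact version of a classical question: which manifolds have a metric all of whose geodesics are closed? After the first non-existence results in \cite{CFP,CN1}, Frauenfelder, Labrousse and Schlenk \cite{FLS} and Dahinden \cite{Da} proved the following extension of the Bott--Samelson theorem.

\begin{quote}
(BS) \emph{Let $M$ be closed and connected, of dimension at least $2$. If a fiber of $ST^*M$ lies on a positive loop of Legendrians, then $\pi_1(M)$ is finite and the integral cohomology ring of the universal cover of $M$ is generated by one element.}
\end{quote}

In the other direction, to our knowledge, positive loops of contactomorphisms of $ST^*M$ have only been known when $M$ is a compact rank one symmetric space or a quotient of one. Exotic spheres are the first manifolds in the gap. A construction of Weinstein gives them metrics for which all geodesics from \emph{one} point return to it simultaneously \cite[Appendix C]{Be}, and hence a positive loop of one fiber. No exotic sphere is known to have a periodic geodesic flow. We prove that all exotic spheres nevertheless carry positive loops of contactomorphisms on their cosphere bundles.

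\subsection{Statement of the results}

Let $\Lambda\subset Y$ be a closed Legendrian and let $\sigma$ be a compactly supported symplectomorphism of $T^*\Lambda$. Cutting $Y$ along a small copy of $T^*\Lambda$ transverse to the Reeb field and regluing by $\sigma$ gives a new contact manifold $Y(\Lambda,\sigma)$; see Subsection \ref{ss:twist}. Our basic construction is the following.

\begin{theorem}\label{thm:twist}
Let $(Y,\alpha)$ be a closed contact manifold whose Reeb flow satisfies $R_1=\id$. Let $\Lambda\subset Y$ be a closed connected Legendrian of dimension at least $2$ with no Reeb chord of length in $(0,1)$. Suppose that $\sigma^m$ is isotopic to the identity through compactly supported symplectomorphisms, for some $m\geq1$. Then $Y(\Lambda,\sigma)$ admits a positive loop of contactomorphisms.

The loop can be chosen to equal $R_{m^2t}$ outside an arbitrarily small neighborhood of $\bigcup_t R_t(\Lambda)$. For a suitable contact form, its Hamiltonian is arbitrarily $C^0$--close to the constant $m^2$.
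\end{theorem}

The main result of the paper is an application of it.

\begin{theorem}\label{thm:main}
Let $P$ be a compact rank one symmetric space of dimension $n\neq4$, and let $\Sigma$ be a homotopy $n$--sphere. Then $ST^*(P\#\Sigma)$ admits a positive loop of contactomorphisms. In particular, so does $ST^*\Sigma$.
\end{theorem}

Here $P$ is a round sphere or a real, complex, quaternionic or octonionic projective space. Combining Theorem \ref{thm:main} with (BS) settles the existence problem for simply connected manifolds of odd dimension.

\begin{corollary}\label{cor:odd}
Let $M$ be a closed simply connected manifold of odd dimension. The following are equivalent:
\begin{enumerate}
\item $ST^*M$ admits a positive loop of contactomorphisms;
\item every closed Legendrian in $ST^*M$ admits a positive loop;
\item some fiber of $ST^*M$ admits a positive loop;
\item $M$ is a homotopy sphere.
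\end{enumerate}
Thus non-negative isotopies define a partial order on $\Cont_0(ST^*M)$ if and only if $M$ is not a homotopy sphere.
\end{corollary}

The link between Theorems \ref{thm:twist} and \ref{thm:main} is a statement about Dehn twists. Let $\tau$ be the Dehn twist of $T^*S^k$. For a diffeomorphism $\varphi$ of $S^k$ with cotangent lift $\varphi_*$, put
\[
\sigma_\varphi=\varphi_*\,\tau\,\varphi_*^{-1}\,\tau^{-1}.
\]
This compactly supported symplectomorphism measures how the twist depends on the parametrization of the sphere. Dimitroglou Rizell and Evans \cite{DRE} showed that, for certain $\varphi$, it is not symplectically isotopic to the identity. The twist $\tau$ itself has infinite order \cite{Se}. In contrast, we have:

\begin{theorem}\label{thm:torsion}
Let $k\geq2$, and let $\varphi$ be an orientation preserving diffeomorphism of $S^k$ such that $\varphi^m$ is isotopic to the identity. Then $\sigma_\varphi^{2m}$ is isotopic to the identity through compactly supported symplectomorphisms of $T^*S^k$.
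\end{theorem}

For $k\geq5$, every orientation preserving $\varphi$ satisfies the hypothesis for some $m$ \cite{Ce,KM}.

Some of the tools are borrowed. The contact forms on mapping tori are those of Giroux \cite{Gi}. The idea of making a correction cheap by shrinking it towards a Legendrian appears in the work of Hedicke and Shelukhin \cite{HS}. The commutator in the proof of Theorem \ref{thm:torsion} is modeled on Milnor's plumbing pairing \cite{Mi}; see \cite{CKS} for a related symplectic construction.

We should also say what is not proved. Our loops are not autonomous, so they give neither periodic Reeb flows nor metrics with closed geodesics. They are not contractible, since cosphere bundles carry no contractible positive loops \cite{EKP,CN1}. The converse of (BS) is not established for general fake projective spaces or fake space forms, or for possible exotic $4$--spheres.

\section{Preliminaries}

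If $\alpha$ is a contact form and $a_t$ is a contact isotopy, its Hamiltonian is defined by $H_t\circ a_t=\alpha(\partial_ta_t)$. A \emph{positive loop} is a smooth family $a_t$, $t\in\R/\Z$, with $a_0=\id$ and $H_t>0$. Positivity does not depend on the choice of $\alpha$. We write $[f,g]=fgf^{-1}g^{-1}$.

\subsection{Symplectomorphisms of cotangent bundles}\label{ss:symp}

Let $\Lambda$ be a closed connected Riemannian manifold of dimension $k\geq2$. We denote points of $T^*\Lambda$ by $w=(q,v)$ and the Liouville form by $\lambda$. Put $D_r=\{|v|\leq r\}$ and $\mu_\eps(q,v)=(q,\eps v)$, so that $\mu_\eps^*\lambda=\eps\lambda$.

Let $\G$ be the group of compactly supported symplectomorphisms of $T^*\Lambda$. Isotopies in $\G$ are smooth and supported in a fixed compact set. We have $H^1_c(T^*\Lambda;\R)\cong H_{2k-1}(\Lambda;\R)=0$. Hence each $\sigma\in\G$ determines a unique compactly supported function $S$ with
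\[
\sigma^*\lambda=\lambda+dS.
\]
If $\sigma$ is supported in $D_r$, then so is $S$, because the complement of $D_r$ is connected. The rescaled map $\sigma_\eps=\mu_\eps\sigma\mu_\eps^{-1}$ corresponds to the function $S_\eps=\eps\, S\circ\mu_\eps^{-1}$.

For $\Lambda=S^k$, choose a smooth function $h\colon[0,\infty)\to[0,\pi]$ with $h(r)=\pi-r$ near $0$, $h'<0$ on $[0,1)$, and $h=0$ on $[1,\infty)$. The \emph{Dehn twist} $\tau\in\G$ moves a covector $(q,v)$ with $v\neq0$ a distance $h(|v|)$ along its geodesic, and is the antipodal map on the zero section. Depending on sign conventions, the motion is forwards or backwards. We take the direction for which (S2) below holds. The proof of Theorem \ref{thm:torsion} applies to both.

\subsection{Twisting along a Legendrian}\label{ss:twist}

Let $\iota\colon\Lambda\to(Y,\alpha)$ be a Legendrian embedding. For small $\delta$, it extends to an embedding of $D_\delta\times(-2\delta,2\delta)$ which pulls $\alpha$ back to $dz+\lambda$ \cite[Theorem 6.2.2]{Ge}. Choose a function $\chi\colon[0,\delta]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $\delta$.

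Given $\sigma\in\G$, take $\eps$ so small that $\sigma_\eps$ is supported in the interior of $D_\delta$ and $1+\chi'S_\eps>0$. On the box $D_\delta\times[0,\delta]$, replace $\alpha$ by the contact form
\begin{equation}\label{eq:box}
dz+\lambda+d\big(\chi(z)S_\eps\big).
\end{equation}
Near the top face this form equals $dz+\sigma_\eps^*\lambda$. Cut $Y$ along that face, and glue the point $(w,\delta)$ of the box to the point $(\sigma_\eps(w),\delta)$ on the other side. The result is a contact manifold $Y(\iota,\sigma)$, also written $Y(\Lambda,\sigma)$. It contains the \emph{push-off} $\iota^+$, which is the zero section at height $3\delta/2$.

All the choices vary in connected families, so Gray's theorem gives the following properties.
\begin{itemize}
\item[(T1)] Up to contactomorphism, $Y(\iota,\sigma)$ depends only on the Legendrian isotopy class of $\iota$ and on the isotopy class of $\sigma$.
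\item[(T2)] $Y(\iota\circ\varphi,\sigma)\cong Y(\iota,\varphi_*\sigma\varphi_*^{-1})$ for every diffeomorphism $\varphi$ of $\Lambda$.
\item[(T3)] $Y(\iota,\sigma_2\sigma_1)\cong\big(Y(\iota,\sigma_1)\big)(\iota^+,\sigma_2)$.
\end{itemize}
Property (T2) is a change of coordinates. Property (T3) is obtained by merging two consecutive boxes into one.

\subsection{Cosphere bundles and Legendrian surgery}

We use two standard facts. The first describes the Weinstein handle decomposition of a cotangent bundle induced by a Morse function on the base; see \cite[Example 11.12]{CE}.

\begin{itemize}
\item[(S1)] Let $M_0$ be a compact $n$--manifold bounded by a sphere. The boundary $Y_0$ of the Weinstein domain $T^*M_0$ contains $\partial M_0$ as a Legendrian sphere. For every diffeomorphism $\iota\colon S^{n-1}\to\partial M_0$, Legendrian surgery on $Y_0$ along $\iota$ yields $ST^*(M_0\cup_\iota D^n)$. The belt sphere is the fiber over the center of $D^n$.
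\end{itemize}

The second is the description of Legendrian surgery by a Dehn twist; see \cite[Section 4]{vK} and \cite{Av}.

\begin{itemize}
\item[(S2)] Legendrian surgery on $Y$ along a parametrized sphere $\iota\colon S^k\to Y$ yields $Y(\iota,\tau)$. The image of the push-off $\iota^+$ is Legendrian isotopic to the belt sphere.
\end{itemize}

The last assertion can be seen in the $O(k+1)$--invariant model of the handle in $\R^{k+1}\times\R^{k+1}$. There the orbits $\{(au,bu):|u|=1\}$ in the surgered hypersurface are Legendrian spheres, and they join the push-off to the belt sphere.

For an orientation preserving diffeomorphism $\varphi$ of $S^{n-1}$, let $\Sigma_\varphi=D^n\cup_\varphi D^n$.

\begin{proposition}\label{prop:cosphere}
Let $M$ be a closed connected manifold of dimension $n\geq3$. Then
\[
ST^*(M\#\Sigma_\varphi)\cong(ST^*M)(j,\sigma_\varphi)
\]
for some parametrization $j$ of a fiber of $ST^*M$.
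\end{proposition}

\begin{proof}
Write $M=M_0\cup_\iota D^n$, so that $M\#\Sigma_\varphi=M_0\cup_{\iota\circ\varphi}D^n$. By (S1), (S2) and (T2),
\[
ST^*M\cong Y_0(\iota,\tau),\qquad
ST^*(M\#\Sigma_\varphi)\cong Y_0(\iota\circ\varphi,\tau)\cong Y_0(\iota,\sigma_\varphi\tau).
\]
By (T3), the last manifold is $(ST^*M)(\iota^+,\sigma_\varphi)$. The push-off $\iota^+$ is Legendrian isotopic to a parametrization of the belt sphere, which is a fiber. Now apply (T1).
\end{proof}

\section{Proof of Theorem \ref{thm:twist}}

Near the Reeb orbits through $\Lambda$, the twisted manifold is a mapping torus of $\sigma$. We first construct a loop of diffeomorphisms of this mapping torus which rotates the base $m^2$ times. We then correct it to a loop of contactomorphisms and check that the correction preserves positivity.

\subsection{Rotating the mapping torus}

Let $\gamma\colon[0,1]\to\G$ be an isotopy from $\id$ to $\sigma^m$. Fix $r$ such that $\sigma$ and all the $\gamma(s)$ lie in the subgroup $\G_r\subset\G$ of maps supported in $D_r$. Fix also a function $\chi\colon[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$. Consider the mapping torus
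\[
T=(T^*\Lambda\times\R)\big/\big((w,\theta+1)\sim(\sigma(w),\theta)\big).
\]
Let $T_r\subset T$ be the compact image of $D_r\times\R$. Its complement is the product $(T^*\Lambda\setminus D_r)\times\R/\Z$.

Let $\A$ be the group, under pointwise composition, of smooth maps $g\colon\R\to\G_r$ such that
\begin{equation}\label{eq:gauge}
g(\theta+1)=\sigma^{-1}g(\theta)\sigma.
\end{equation}
Each $g\in\A$ defines a diffeomorphism $\hat g(w,\theta)=(g(\theta)w,\theta)$ of $T$. The powers of $\sigma$, regarded as constant maps, belong to $\A$. We write $g\simeq g'$ if $g$ and $g'$ are joined by a smooth path in $\A$. This relation is compatible with products.

The isotopy $\gamma$ need not commute with $\sigma$, so it need not be a path in $\A$. The next lemma says that this defect disappears after taking one more $m$--th power.

\begin{lemma}\label{lem:gauge}
We have $\sigma^{m^2}\simeq\id$ in $\A$.
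\end{lemma}

\begin{proof}
Let $\ell\colon[0,1]\to\G_r$ be a smooth loop based at $\id$. Define $\langle\ell\rangle\in\A$ to be $\ell(\chi(\theta))$ for $\theta\in[0,1]$, extended by \eqref{eq:gauge}. Then $\langle\ell\ell'\rangle=\langle\ell\rangle\langle\ell'\rangle$ for the pointwise product of loops, and $\langle\ell\rangle\simeq\id$ if $\ell$ is null-homotopic. The translates $\langle\ell\rangle(\,\cdot+u)$, $u\in[0,1]$, form a path in $\A$. Therefore
\begin{equation}\label{eq:conj}
\langle\ell\rangle\simeq\langle\sigma^{-1}\ell\sigma\rangle.
\end{equation}

Put $\gamma_j=\sigma^j\gamma\sigma^{-j}$. Each $\gamma_j$ is a path from $\id$ to $\sigma^m$, so $\ell_j=\gamma_{j+1}\gamma_j^{-1}$ is a based loop. Since $\ell_j=\sigma^j\ell_0\sigma^{-j}$, relation \eqref{eq:conj} gives $\langle\ell_j\rangle\simeq\langle\ell_0\rangle$.

For $s,\theta\in[0,1]$, define
\[
g_s(\theta)=\gamma_1(u)\,\gamma_0(u)^{-1}\,\gamma_0(s),\qquad u=s+(1-s)\chi(\theta).
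\]
Near $\theta=0$ this equals $\gamma_1(s)$. Near $\theta=1$ it equals $\gamma_0(s)=\sigma^{-1}\gamma_1(s)\sigma$. Hence $g_s$ extends to a smooth path in $\A$, with $g_0=\langle\ell_0\rangle$ and $g_1=\sigma^m$. It follows that
\[
\sigma^{m^2}\simeq\langle\ell_0\rangle^m\simeq\langle\ell_{m-1}\cdots\ell_1\ell_0\rangle=\langle\gamma_m\gamma_0^{-1}\rangle.
\]
The loop $\gamma_m\gamma_0^{-1}$ is $x\mapsto[\gamma(1),\gamma(x)]$. It is contracted by the based loops
\[
x\mapsto\big[\gamma\big(x+u(1-x)\big),\gamma(x)\big],\qquad u\in[0,1],
\]
since the loop with $u=0$ is constant.
\end{proof}

Put $N=m^2$. Choose a path $g_t$ in $\A$ which equals $\id$ near $t=0$ and $\sigma^N$ near $t=1$. The flow $\rho_t(w,\theta)=(w,\theta+t)$ on $T$ satisfies $\rho_N=\hat g_1$. Therefore
\[
F_t=\rho_{Nt}\circ\hat g_t^{-1},\qquad t\in\R/\Z,
\]
is a smooth loop of diffeomorphisms of $T$ with $F_0=\id$. It has three properties:
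\begin{itemize}
\item[(F1)] $\theta\circ F_t=\theta+Nt$ modulo $\Z$;
\item[(F2)] $F_t$ maps fibers to fibers symplectically;
\item[(F3)] $F_t=\rho_{Nt}$ outside $T_r$.
\end{itemize}

\subsection{Correction to a contact loop}

The form $\beta=\lambda+d(\chi(\theta)S)$ on $T^*\Lambda\times[0,1]$ descends to $T$, and equals $\lambda$ outside $T_r$. Put $\alpha^\eps=d\theta+\eps\beta$.

\begin{lemma}\label{lem:gray}
For all small $\eps>0$, the form $\alpha^\eps$ is contact, and $(T,\ker\alpha^\eps)$ has a loop of contactomorphisms $a^\eps_t$ which equals $\rho_{Nt}$ outside $T_r$. Its Hamiltonian tends uniformly to $N$ as $\eps\to0$.
\end{lemma}

\begin{proof}
For $t\in\R/\Z$ and $s\in[0,1]$, put
\[
\beta_{t,s}=(1-s)\beta+sF_t^*\beta,\qquad \alpha^\eps_{t,s}=d\theta+\eps\beta_{t,s}.
\]
Then $\alpha^\eps_{t,0}=\alpha^\eps$, and $\alpha^\eps_{t,1}=F_t^*\alpha^\eps$ by (F1). By (F3), $\beta_{t,s}=\lambda$ outside $T_r$.

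By (F2), $d\beta_{t,s}$ restricts to the symplectic form $d\lambda$ on each fiber. Since $T_r$ is compact, there is $\eps_0>0$ such that $d\beta_{t,s}$ is non-degenerate on $\ker\alpha^\eps_{t,s}$ for all $t$, $s$ and all $\eps\in[0,\eps_0]$. For $\eps>0$, this says that $\alpha^\eps_{t,s}$ is a contact form.

Define a vector field $X^\eps_{t,s}$ by
\[
\alpha^\eps_{t,s}(X^\eps_{t,s})=0,\qquad
\big(i_{X^\eps_{t,s}}d\beta_{t,s}+\partial_s\beta_{t,s}\big)\big|_{\ker\alpha^\eps_{t,s}}=0.
\]
It depends smoothly on $(t,s,\eps)$, including at $\eps=0$. It vanishes outside $T_r$, and it vanishes everywhere when $t=0$. Let $\psi^\eps_t$ be the diffeomorphism obtained by integrating it from $s=0$ to $s=1$. Then $\psi_t^\eps$ is a smooth loop, supported in $T_r$, with $\psi^\eps_0=\id$.

For $\eps>0$, the equations defining $X^\eps_{t,s}$ are those of Gray's theorem for the path $s\mapsto\alpha^\eps_{t,s}$. So $(\psi^\eps_t)^*F_t^*\alpha^\eps$ is a positive multiple of $\alpha^\eps$. Thus
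\[
a^\eps_t=F_t\circ\psi^\eps_t
\]
is a loop of contactomorphisms, equal to $\rho_{Nt}$ outside $T_r$.

For $\eps=0$, the field $X^0_{t,s}$ is tangent to the fibers, so $\theta\circ a^0_t=\theta+Nt$. The function $\alpha^\eps(\partial_ta^\eps_t)$ is continuous in $(\eps,t)$ and in the point of $T$. It equals $N$ when $\eps=0$, and also outside $T_r$. By compactness, it tends uniformly to $N$ as $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twist}]
Take a neighborhood of $\Lambda$ as in Subsection \ref{ss:twist}, and consider the map
\[
D_\delta\times\R/\Z\to Y,\qquad(w,\theta)\mapsto R_\theta(w,0).
\]
It is a local diffeomorphism which pulls $\alpha$ back to $d\theta+\lambda$. The hypothesis on chords says that it is injective on $\Lambda\times\R/\Z$. Hence it is an embedding when $\delta$ is small.

Perform the twist inside this tube. By \eqref{eq:box} and Gray's theorem, $Y(\Lambda,\sigma)$ is obtained by replacing the tube with the mapping torus of $\sigma_\eps|_{D_\delta}$, equipped with the form $d\theta+\lambda+d(\chi(\theta)S_\eps)$. The rescaling $\mu_\eps$ identifies this mapping torus with $(T_{\delta/\eps},\alpha^\eps)$.

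Take $\eps$ so small that $\delta/\eps>r$ and that the loop $a_t^\eps$ of Lemma \ref{lem:gray} has positive Hamiltonian. Near the boundary of the tube, this loop equals $R_{Nt}$. We extend it by $R_{Nt}$ to the rest of $Y(\Lambda,\sigma)$, and obtain a positive loop. The remaining assertions follow by taking $\delta$ and then $\eps$ small.
\end{proof}

\section{Proof of Theorem \ref{thm:torsion}}

Let $\Gamma=\pi_0(\G)$ be the group of isotopy classes of compactly supported symplectomorphisms of $T^*S^k$. Conjugation by $\varphi_*$ induces an automorphism $\Phi$ of $\Gamma$. It depends only on the isotopy class of $\varphi$, so $\Phi^m=\id$. Denote the classes of $\tau$ and $\sigma_\varphi$ by $\mathbf t$ and $\mathbf s$, so that $\mathbf s=\Phi(\mathbf t)\mathbf t^{-1}$. Put
\[
\mathbf c=\Phi(\mathbf s)\,\mathbf s^{-1}.
\]
The main step is to show that $\mathbf c$ is central and fixed by $\Phi$. We do this by localizing it in a star-shaped region.

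\subsection{Local mapping classes}

Call an element of $\G$ \emph{local} if it is supported in the image of a symplectic embedding $e\colon\Omega\to T^*S^k$, where $\Omega\subset\R^{2k}$ is open and star-shaped about $0$.

\begin{lemma}\label{lem:local}
The class of a local element is central in $\Gamma$ and is fixed by $\Phi$.
\end{lemma}

\begin{proof}
Write the element as $eue^{-1}$, with $u$ compactly supported in $\Omega$. For $b\in(0,1]$, the symplectomorphism $x\mapsto b\,u(x/b)$ is also compactly supported in $\Omega$. So the class has representatives supported arbitrarily close to $e(0)$. Conjugating by a compactly supported Hamiltonian isotopy, we get representatives supported arbitrarily close to any prescribed point.

If this point lies outside the support of a given element of $\G$, the representative commutes with that element. Hence the class is central. By the disk theorem, $\varphi$ is isotopic to a diffeomorphism supported in a disk. Choosing the point outside the support of its cotangent lift shows that the class is fixed by $\Phi$.
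\end{proof}

\begin{lemma}\label{lem:cross}
Let $L_1$ and $L_2$ be closed embedded Lagrangian disks in $T^*S^k$ which intersect transversely in a single point $x$, interior to both. Then every element of $\G$ supported in a sufficiently small neighborhood of $L_1\cup L_2$ is local.
\end{lemma}

\begin{proof}
Choose a Darboux chart at $x$ in which $L_1$ and $L_2$ are the planes $\R^k\times0$ and $0\times\R^k$. The resulting parametrizations of the $L_i$ near $x$ extend to diffeomorphisms $D^k\to L_i$. The relative Weinstein neighborhood theorem then extends the germ of the chart along each of the two disks.

The disks meet only at $x$. So the two extensions fit together into a symplectomorphism from a neighborhood of $(D^k\times0)\cup(0\times D^k)$ onto a neighborhood of $L_1\cup L_2$. The set $(D^k\times0)\cup(0\times D^k)$ is star-shaped, and so are its metric neighborhoods.
\end{proof}

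\subsection{The commutator}

\begin{proposition}\label{prop:central}
The class $\mathbf c$ is central in $\Gamma$, and $\Phi(\mathbf c)=\mathbf c$.
\end{proposition}

\begin{proof}
Fix points $q_1,q_2\in S^k$ at distance $\pi/2$. Let $B_1$ and $B_2$ be the closed balls of small radius $\eta$ around them.

Isotope $\varphi$ to a diffeomorphism supported in a coordinate disk, and conjugate it by dilations of the chart and by rotations. This gives diffeomorphisms $\varphi_1$ and $\varphi_2$, isotopic to $\varphi$ and supported in $B_1$ and $B_2$ respectively. Dilations do not change the size of first derivatives. Hence the differentials of the $\varphi_i^{\pm1}$ are bounded by a constant $A>1$ independent of $\eta$.

Let $f_i$ be the cotangent lift of $\varphi_i$, and put $g=\tau f_2^{-1}\tau^{-1}$. Then $f_2g$ represents $\mathbf s$. The maps $f_1$ and $f_2$ have disjoint supports, so they commute. Therefore $\mathbf c$ is represented by
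\begin{equation}\label{eq:c}
f_1(f_2g)f_1^{-1}(f_2g)^{-1}=f_2\,[f_1,g]\,f_2^{-1}.
\end{equation}
We claim that $[f_1,g]$ is local when $\eta$ is small.

The maps $f_1$ and $g$ are supported in, and preserve, the closed sets
\[
U=T^*S^k|_{B_1}\qquad\text{and}\qquad V=\tau\big(T^*S^k|_{B_2}\big)
\]
respectively. Put $C=U\cap V$. Then $[f_1,g]$ fixes every point $x$ outside $C\cup f_1(C)\cup g(C)$. This is clear if $x\notin U\cup V$. If $x\in U\setminus V$, then $g$ fixes both $x$ and $f_1^{-1}(x)$, so $[f_1,g](x)=x$. If $x\in V\setminus U$, then $f_1$ fixes both $x$ and $g^{-1}(x)$, with the same conclusion.

The twist $\tau$ is the identity outside $D_1$, and $B_1\cap B_2=\emptyset$. Hence $C\subset D_1$. Since $\tau$ preserves $|v|$, the bound on the differentials gives $f_1(C)\subset U\cap D_A$ and $g(C)\subset V\cap D_A$. Thus $[f_1,g]$ is supported in the compact set $(U\cup V)\cap D_A$. As $\eta\to0$, these sets decrease to $L_1\cup L_2$, where
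\[
L_1=T^*_{q_1}S^k\cap D_A,\qquad L_2=\tau\big(T^*_{q_2}S^k\cap D_A\big).
\]

For $v\neq0$, the base point of $\tau(q_2,v)$ is $\exp_{q_2}(\pm h(|v|)\,v/|v|)$, the sign being fixed by our convention. For $v=0$ it is $-q_2$. Since $0\leq h\leq\pi$, this base point equals $q_1$ for exactly one $v$. At that $v$ we have $h(|v|)=\pi/2$, $h'(|v|)\neq0$ and $|v|<1$. So the projection $L_2\to S^k$ is a local diffeomorphism there. Consequently, $L_1$ and $L_2$ meet transversely in a single interior point, and Lemma \ref{lem:cross} proves the claim.

By \eqref{eq:c}, $\mathbf c$ is the image under $\Phi$ of the class of a local element. Lemma \ref{lem:local} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torsion}]
By definition, $\Phi(\mathbf s)=\mathbf c\,\mathbf s$. Proposition \ref{prop:central} then gives $\Phi^j(\mathbf s)=\mathbf c^j\mathbf s$ for all $j\geq0$. Taking $j=m$, we get $\mathbf c^m=1$.

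Next, iterating $\Phi(\mathbf t)=\mathbf s\,\mathbf t$ and using that $\mathbf c$ is central, we find
\[
\mathbf t=\Phi^m(\mathbf t)=\Phi^{m-1}(\mathbf s)\cdots\Phi(\mathbf s)\,\mathbf s\,\mathbf t
=\mathbf c^{\,m(m-1)/2}\,\mathbf s^m\,\mathbf t.
\]
Hence $\mathbf s^{2m}=\mathbf c^{-m(m-1)}=1$.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:odd}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
All geodesics of $P$ are simple closed curves of the same length \cite[Chapter 3]{Be}. Scale the metric so that this length is $1$. The geodesic flow is then a Reeb flow on $ST^*P$ with $R_1=\id$. Since the geodesics are simple, a fiber has no Reeb chord of length in $(0,1)$.

If $n\leq6$ and $n\neq4$, every homotopy $n$--sphere is diffeomorphic to $S^n$. In this case the geodesic flow is the required loop.

Let $n\geq7$. By Smale \cite{Sm}, $\Sigma=\Sigma_\varphi$ for an orientation preserving diffeomorphism $\varphi$ of $S^{n-1}$. By Cerf \cite{Ce}, the group of isotopy classes of such diffeomorphisms is the group $\Theta_n$ of homotopy spheres. This group is finite by Kervaire and Milnor \cite{KM}. Let $m$ be the order of $\varphi$ in it.

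Theorem \ref{thm:torsion} shows that $\sigma_\varphi^{2m}$ is isotopic to the identity in $\G$. Proposition \ref{prop:cosphere} identifies $ST^*(P\#\Sigma)$ with $(ST^*P)(j,\sigma_\varphi)$, where $j$ parametrizes a fiber. Theorem \ref{thm:twist} now provides a positive loop.
\end{proof}

\begin{remark}
The proof describes the loop rather precisely. Let $m$ be the order of $\Sigma$ in $\Theta_n$. Outside an arbitrarily thin neighborhood of the geodesics through one point, the loop is the geodesic flow of $P$ traversed $4m^2$ times.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:odd}]
A positive loop of contactomorphisms moves every closed Legendrian along a positive loop. So (1) implies (2), and (2) clearly implies (3).

Assume (3). By (BS), the ring $H^*(M;\Z)$ is generated by one element $x$. The top cohomology group is infinite cyclic and has odd degree, so $x$ has odd degree. Then $2x^2=0$, and no power $x^j$ with $j\geq2$ can generate the top group. Hence $x$ has top degree. Thus $M$ is a simply connected homology sphere, and therefore a homotopy sphere. This proves (4).

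Finally, (4) implies (1) by Theorem \ref{thm:main} with $P=S^n$, since $n$ is odd. The statement about the partial order follows from the criterion of Eliashberg and Polterovich \cite{EP}.
\end{proof}

\end{document}
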